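# Additive functionals as rough paths, started from almost every point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deuschel, Orenshtein and Perkowski proved a rough path invariance principle for additive functionals of Markov processes started in equilibrium. We prove that it holds from almost every starting point, for every observable in $L^2\cap\mathcal H^{-1}$, if the process is reversible or, more generally, satisfies the sector condition. At the first level of the rough path, the reversible case answers a 1986 question of Kipnis and Varadhan. We deduce the quenched rough invariance principle for ergodic random conductances under a first moment condition, in every dimension. An example shows that the resolvent hypothesis of the stationary theorem does not suffice for a quenched theorem.

## 1. Introduction

### 1.1. Setting

We identify a path $Z$ with its increments $Z_{s,t}=Z_t-Z_s$. The $p$-variation of a two-parameter function $\Xi$ is
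$$V_p(\Xi;[a,b])=\sup_{a\le t_0<\dots<t_k\le b}\Big(\sum_i|\Xi_{t_i,t_{i+1}}|^p\Big)^{1/p}.$$
For a càdlàg path $Z$ in $\mathbb R^d$ of locally bounded variation, put
$$\mathbb Z_{s,t}=\int_{(s,t]}Z_{s,r-}\otimes dZ_r,\qquad \mathbf Z^n_{s,t}=(Z^n_{s,t},\mathbb Z^n_{s,t})=(n^{-1/2}Z_{ns,nt},\,n^{-1}\mathbb Z_{ns,nt}).$$
For a Brownian motion $B$ with covariance $\Sigma$ and a matrix $G$, define, using the Itô integral,
$$\mathbf B^{\Sigma,G}_{s,t}=\Big(B_{s,t},\ \int_s^tB_{s,r}\otimes dB_r+(t-s)G\Big).$$
We write $\mathbf Z^n\Rightarrow\mathbf B^{\Sigma,G}$ if, on every interval $[0,T]$, the processes $\mathbf Z^n_{0,\cdot}$ converge in law to $\mathbf B^{\Sigma,G}_{0,\cdot}$ in the Skorokhod topology, and $V_p(Z^n)+V_{p/2}(\mathbb Z^n)$ is tight for every $p>2$. By interpolation [DOP, Lemma 2.3], this gives convergence in law in the $p$-variation rough path topology for all $p\in(2,3)$.

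The setting of [DOP] is as follows. Let $X$ be a càdlàg Markov process on a Polish space, with ergodic invariant probability $\pi$. Its semigroup $(T_t)$ is strongly continuous on $L^2(\pi)$, with generator $\mathcal L$, and $\mathcal L,\mathcal L^*$ have a common core $\mathcal C$. With $\langle\cdot,\cdot\rangle$ the inner product of $L^2(\pi)$, set
$$\|u\|_{\mathcal H^1}^2=\langle-\mathcal Lu,u\rangle,\qquad \|F\|_{\mathcal H^{-1}}=\sup\{\langle F,u\rangle:u\in\mathcal C,\ \|u\|_{\mathcal H^1}\le1\}.$$
Let $F$ be $\mathbb R^d$-valued with components in $L^2\cap\mathcal H^{-1}$. Put $Z_t=\int_0^tF(X_s)\,ds$ and $\Phi_\lambda=(\lambda-\mathcal L)^{-1}F$. The resolvent condition is
$$\lambda\|\Phi_\lambda\|_{L^2}^2\to0\quad\text{and}\quad \Phi_\lambda\text{ converges in }\mathcal H^1\qquad(\lambda\downarrow0).\tag{R}$$
It holds for every such $F$ under the sector condition ([Va], [KLO, §2.7]):
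$$|\langle\mathcal Lu,w\rangle|\le K\|u\|_{\mathcal H^1}\|w\|_{\mathcal H^1},\qquad u,w\in\mathcal C.\tag{S}$$
Reversible processes satisfy (S) with $K=1$. We write $\mathbb P$ for the stationary law and $\mathbb P_x$ for its conditional law given $X_0=x$. A statement is *quenched* if it holds under $\mathbb P_x$ for $\pi$-a.e. $x$.

### 1.2. Previous results

The main theorem of [DOP] (Theorem 3.3) states that (R) implies $\mathbf Z^n\Rightarrow\mathbf B^{\Sigma,G}$ under $\mathbb P$, where
$$G=\lim_{\lambda\downarrow0}\pi(F\otimes\Phi_\lambda),\qquad \Sigma=G+G^{\mathsf T}.\tag{1}$$
The limit is the Stratonovich Brownian rough path with area correction $\Gamma=\frac12(G-G^{\mathsf T})$.

Kipnis and Varadhan [KV, Remark 1.7] asked whether their invariance principle for reversible processes is quenched. This is stated as a conjecture, in discrete and continuous time, in [Pe, §2.2]. To my knowledge, all previous positive results need additional hypotheses; see [DL, CP, CM, BPP]. For a reversible chain and an observable with spectral measure $\rho$, the conjectured condition is $\int(1-t)^{-1}\rho(dt)<\infty$. Cuny and Peligrad [CP] proved the quenched central limit theorem when
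$$\int\frac{(\log^+|\log(1-t)|)^2}{1-t}\,\rho(dt)<\infty.$$
Cuny and Merlevède [CM] proved the quenched functional theorem, without reversibility, under the Maxwell–Woodroofe condition.

For ergodic nearest-neighbour conductances $\omega$, the quenched invariance principle was known for $\omega,\omega^{-1}\in L^1$ when $d\le2$ [Bi]. For $d\ge3$, Bella and Schäffner [BS], improving on [ADS], require $\omega\in L^a$ and $\omega^{-1}\in L^b$ with $a,b>1$ and $1/a+1/b<2/(d-1)$. Bäumler, Berger, Orenshtein and Slowik [BBOS] recently proved the annealed rough invariance principle under the hypotheses of Corollary 3 below. Their quenched theorem also assumes a stationary potential for the corrector with $2+\varepsilon$ moments.

### 1.3. New results

**Theorem 1.** *Assume (S), and let $F$ have components in $L^2\cap\mathcal H^{-1}$. Then, for $\pi$-a.e. $x$, we have $\mathbf Z^n\Rightarrow\mathbf B^{\Sigma,G}$ under $\mathbb P_x$, with $\Sigma,G$ as in (1).*

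We derive this from a discrete-time theorem. Let $(\Omega,\mathbb P,\theta)$ be an ergodic probability-preserving system on a standard Borel space. Let $(\mathcal F_k)_{k\ge0}$ be a filtration of countably generated $\sigma$-fields with $\theta^{-1}\mathcal F_k\subset\mathcal F_{k+1}$. Let $X_0$ be $\mathcal F_0$-measurable with law $\pi$ on a Polish space $E$, and let $X_k=X_0\circ\theta^k$.

For $\zeta\in L^1(\mathcal F_1)$ write $\zeta_i=\zeta\circ\theta^i$ and $\bar\zeta(x)=\mathbb E_x\zeta$. We assume the Markov property $\mathbb E[\zeta_i\mid\mathcal F_i]=\bar\zeta(X_i)$. Every stationary ergodic Markov chain on $E$ fits this framework.

Let $P$ be the transition operator. Put $A=\mathrm{Id}-P$, $\nabla u=u(X_1)-u(X_0)$, and
$$\mathcal E(u)=\langle Au,u\rangle=\tfrac12\mathbb E(\nabla u)^2,\qquad \|f\|_{-1}=\sup\{\langle f,u\rangle:\mathcal E(u)\le1\}.$$
The discrete sector condition is that, for some $K\ge1$,
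$$|\langle Au,w\rangle|\le K\,\mathcal E(u)^{1/2}\mathcal E(w)^{1/2},\qquad u,w\in L^2(\pi).\tag{2}$$
Call $\xi\in L^2(\mathcal F_1)$ *admissible* if $\|\xi\|_*:=\|\xi\|_{L^2}+\|\bar\xi\|_{-1}<\infty$. Vectors are treated componentwise. Set
$$S^\xi_k=\sum_{0\le i<k}\xi_i,\qquad \Delta Y_i=Y_{i+1}-Y_i,\qquad I(Y,Y')_{s,t}=\sum_{s\le i<t}Y_{s,i}\otimes\Delta Y'_i .$$

**Theorem 2.** *Assume (2), and let $\xi$ be admissible and $\mathbb R^d$-valued. There are $u_r\in L^2(\pi;\mathbb R^d)$ with $\|Au_r-\bar\xi\|_{-1}\to0$. For any such sequence, the limits*
$$m=\lim_r(\xi+\nabla u_r)\ \text{ in }L^2,\qquad \gamma=\lim_r\mathbb E[\xi\otimes u_r(X_1)]$$
*exist, and $\bar m=0$. Put $\Sigma=\mathbb E[m\otimes m]$.*

*(a) For $\pi$-a.e. $x$ and every $p>2$, in $\mathbb P_x$-probability,*
$$n^{-1/2}V_p(S^\xi-S^m;[0,n])\to0,$$
$$n^{-1}V_{p/2}\big(I(S^\xi,S^\xi)_{s,t}-I(S^m,S^m)_{s,t}-(t-s)\gamma;\,[0,n]\big)\to0.$$

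*(b) Let $Z$ be a càdlàg process with $Z_0=0$, $Z_1=\xi$, $Z_{s+1,t+1}=Z_{s,t}\circ\theta$ and $V_1(Z;[0,1])\in L^2$. Then $\mathbf Z^n\Rightarrow\mathbf B^{\Sigma,\,\gamma+\mathbb E\mathbb Z_{0,1}}$ under $\mathbb P_x$ for $\pi$-a.e. $x$.*

For a reversible chain, $\|f\|_{-1}^2=\int(1-t)^{-1}\rho(dt)$. Taking $\xi=f(X_0)$ and $Z_t=S^\xi_{\lfloor t\rfloor}$ therefore proves the Kipnis–Varadhan conjecture in discrete time. Theorem 1 proves it in continuous time.

**Corollary 3.** *Let $\omega(y,z)=\omega(z,y)\ge0$, $y\ne z$, be stationary ergodic conductances on the $d$-dimensional integer lattice. Assume that there is a.s. a unique infinite cluster and that $\mathbf E\sum_z\omega(0,z)|z|^2<\infty$. There are deterministic $\Sigma',G'$ such that, for a.e. $\omega$ whose infinite cluster contains $0$, the walk $Z$ started at $0$ with jump rates $\omega$ satisfies $\mathbf Z^n\Rightarrow\mathbf B^{\Sigma',G'}$. If $\mathbf E[1/\omega(0,e)]<\infty$ for all $|e|=1$, then $\Sigma'$ is positive definite.*

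Condition (S) is stronger than (R). Some strengthening is necessary.

**Theorem 4.** *There are a process in the setting of §1.1 and a real $F\in L^2\cap\mathcal H^{-1}$ satisfying (R) such that, for $\pi$-a.e. $x$, the sequence $Z_n/\sqrt n$ is not tight under $\mathbb P_x$.*

**Method.** The stationary theory uses the forward–backward martingale decomposition of Lyons and Zheng [LZ]. Conditioning on $X_0$ destroys the backward martingale property. We therefore arrange that backward martingales are only integrated against processes whose size is summable, in a suitable sense, over the time scales $4^j$. These integrals tend to zero almost surely, and almost sure statements survive conditioning. The small processes come from a resolvent with a weight adapted to the observable. The weight amounts to a time change, a device used for periodic diffusions in [BM].

## 2. Preliminaries

In §§2–5 we assume (2), and all processes are real-valued. Constants $c$ depend only on exponents and the dimension. Constants $C$ may also depend on the chain, the observable and localization levels, but not on scale parameters.

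For a process on $\{0,\dots,n\}$, write $[Y]_l=\sum_{i<l}(\Delta Y_i)^2$, $[Y]=[Y]_n$ and $|Y|_\infty=\max_i|Y_i|$. For a martingale $N$, an adapted process $Y$, $p>2$ and $1\le s<\infty$,
$$\|V_p(N)\|_{L^s}\le c\,\|[N]^{1/2}\|_{L^s},\tag{3}$$
$$\|V_{p/2}(I(Y,N))\|_{L^s}\le c\,\|V_p(Y)\|_{L^\infty}\|[N]^{1/2}\|_{L^s}.\tag{4}$$
These are the inequalities of Lépingle [Le] and of Friz and Zorin-Kranich [FZK, Theorem 1.1, with $q_1=\infty$], combined with the Burkholder–Davis–Gundy (BDG) inequality.

To *freeze $Y$ at level $a$* means to replace it by $Y_{i\wedge(\tau-1)}$, where $\tau$ is the first $i$ with $V_p(Y;[0,i])>a$. The frozen process is adapted, has $p$-variation at most $a$, and equals $Y$ on $\{V_p(Y)\le a\}$.

We use the 1-Lipschitz functions
$$\phi_k(y)=\operatorname{sgn}(y)\min\{(|y|-2^{-k})_+,\,2^{-k}\},\qquad k\ge1.$$
They satisfy $\sum_k\phi_k(y)=y$ for $|y|\le1$.

Fix $f\in L^2(\pi)$ with $\|f\|_{-1}<\infty$. By the Riesz theorem there is $g=g(X_0,X_1)$ with
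$$\|g\|_{L^2}\le\|f\|_{-1},\qquad \langle f,u\rangle=\mathbb E[g\,\nabla u]\quad(u\in L^2(\pi)).\tag{5}$$
Thus $f=\hat g-\bar g$, where $\hat g(x)=\mathbb E[g\mid X_1=x]$. Consequently
$$f(X_i)=\big(g_i-\bar g(X_i)\big)+\big(\hat g(X_{i+1})-g_i\big)+\hat g(X_i)-\hat g(X_{i+1}).\tag{6}$$
The first bracket is a martingale difference. The second is a martingale difference for the time-reversed chain. Doob's inequality gives
$$\mathbb E\max_{k\le n}\Big|\sum_{i<k}f(X_i)\Big|^2\le cn\|f\|_{-1}^2.\tag{7}$$

## 3. A weighted resolvent

Define
$$W(x)=1+\mathbb E[g^2\mid X_0=x]+\mathbb E[g^2\mid X_1=x],\qquad d\mu=W\,d\pi.$$
The measure $\mu$ is finite. If $\nabla u\neq0$, then $u(X_0)\ne0$ or $u(X_1)\ne0$. So (5) and Cauchy–Schwarz give
$$|\langle f,u\rangle|^2\le2\,\mu(u\ne0)\,\mathcal E(u).\tag{8}$$
For $j\ge1$, let $v_j$ solve
$$(4^{-j}W+A)v_j=2^{-j}f.\tag{9}$$
It is the fixed point of the strict contraction $v\mapsto(1+4^{-j}W)^{-1}(2^{-j}f+Pv)$ of $L^2(\pi)$. In particular $Wv_j\in L^2(\pi)$.

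**Proposition 5.** *There are $q,C<\infty$ such that $\sum_j\mu(|v_j|>\varepsilon)\le C\varepsilon^{-q}$ for $0<\varepsilon\le1$.*

The reversible case is short. The operator $W^{-1}A$ is then self-adjoint and nonnegative on $L^2(\mu)$, with quadratic form $\mathcal E$. Hence the spectral measure $\varrho$ of $f/W$ satisfies $\int t^{-1}\varrho(dt)\le\|f\|_{-1}^2$, and
$$\sum_j\int v_j^2\,d\mu=\int\sum_j\frac{4^{-j}}{(4^{-j}+t)^2}\,\varrho(dt)\le c\|f\|_{-1}^2.$$

The general case needs two lemmas. The first is modelled on the Gurarii–James estimates for basic sequences [Ja]. Put $\mathsf a(u,w)=\langle A^*u,w\rangle$. In this section, $L^1$ norms refer to $\pi$.

**Lemma 6.** *There is $\beta\in(0,1)$ such that, whenever $L$ is a power of two and $u_1,\dots,u_L\in L^2(\pi)$,*
$$\mathcal E\Big(\sum_{l=1}^Lu_l\Big)\le4L^\beta\sum_{l\le l'}|\mathsf a(u_l,u_{l'})|.$$

*Proof.* Let $\mathsf a_+$ and $\mathsf a_-$ be the symmetric and antisymmetric parts of $\mathsf a$. Suppose $\mathcal E(u)=\mathcal E(w)=1$, and let $s=\mathsf a_+(u,w)$. By (2),
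$$|\mathsf a_-(u,w)|=|\mathsf a_-(u,w-su)|\le K\sqrt{1-s^2}.$$
This is at most $|s|/2$ if $|s|\ge\kappa:=2K/\sqrt{1+4K^2}$. So in all cases $|s|\le\kappa+2|\mathsf a(u,w)|$. By homogeneity, for all $u,w$,
$$\mathcal E(u+w)\le(1+\kappa)\big(\mathcal E(u)+\mathcal E(w)\big)+4|\mathsf a(u,w)|.$$
Apply this to the first and second halves of the sum, and use induction with $2^\beta=1+\kappa$. ∎

**Lemma 7.** *Let $h_j,\tilde h_j:E\to[0,1]$, $1\le j\le J$, be measurable, with $\tilde h_j=1$ on $\{h_j>0\}$. Suppose $\Lambda\ge1$ and*
$$\sum_j\Big(\int\tilde h_j\,d\mu+4^j\|A^*h_j\|_{L^1}+4^j\|A^*\tilde h_j\|_{L^1}\Big)\le\Lambda.$$
*Then $|\langle f,\sum_j2^jh_j\rangle|\le C\Lambda^{(1+\beta)/2}$, with $C$ independent of $J$, $\Lambda$ and the functions $h_j,\tilde h_j$.*

*Proof.* We regroup the sum according to the number of larger scales present at each point. Put $b_j=\sum_{i\ge j}\tilde h_i$ and
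$$e_j=\|A^*h_j\|_{L^1}+\|A^*b_j\|_{L^1}+\mathcal E(h_j)+\mathcal E(b_j).$$
For $0\le h\le1$ we have $\mathcal E(h)\le\|A^*h\|_{L^1}$. Cauchy–Schwarz gives $\mathcal E(b_j)\le2\sum_{i\ge j}2^{i-j}\mathcal E(\tilde h_i)$. Summing geometric series yields
$$\sum_j4^je_j\le C\Lambda.\tag{10}$$

Choose a smooth $\chi\ge0$ supported in $(-1,1)$ whose integer translates sum to $1$. For $l\ge1$, set
$$h_{jl}=h_j\,\chi(b_j-l),\qquad u_l=\sum_j2^jh_{jl}.$$
Since $b_j\ge1$ on $\{h_j>0\}$, we have $\sum_{l\ge1}h_{jl}=h_j$. The absolute values of the first and second derivatives of $(h,b)\mapsto h\chi(b-l)$, summed over $l$, are bounded on $[0,1]\times\mathbb R$. Applying Taylor's formula inside $A^*u(x)=\mathbb E[\nabla u\mid X_1=x]$ therefore gives
$$\sum_l\mathcal E(h_{jl})\le\sum_l\|A^*h_{jl}\|_{L^1}\le Ce_j.\tag{11}$$
We claim that
$$\sum_{l\le l'}|\mathsf a(u_l,u_{l'})|\le C\Lambda.\tag{12}$$

*Terms with $l'\le l+2$.* For fixed $x$, the numbers $b_j(x)$ with $h_j(x)>0$ are at mutual distance at least $1$. So, for fixed $x$ and $l$, at most two of the $h_{jl}(x)$ are nonzero. It follows that $(\nabla u_l)^2\le4\sum_j4^j(\nabla h_{jl})^2$. Thus $\sum_l\mathcal E(u_l)\le C\Lambda$ by (10) and (11), and (2) bounds these terms.

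*Terms with $l'\ge l+3$.* Expand
$$\mathsf a(u_l,u_{l'})=\sum_{i,j}2^{i+j}\langle A^*h_{jl},h_{il'}\rangle.$$
Since $\sum_{l'}h_{il'}\le1$, the terms with $i\le j$ contribute at most $C\sum_j4^je_j$ in total, by (11).

Now let $i>j$. If $h_{jl}(x)>0$ and $h_{il'}(y)>0$, then $b_i(x)\le b_j(x)<l+1$ and $b_i(y)>l+2$. In particular $h_{jl}h_{il'}=0$, and
$$\sum_{l'\ge l+3}|\langle A^*h_{jl},h_{il'}\rangle|=\sum_{l'\ge l+3}\mathbb E[h_{jl}(X_0)h_{il'}(X_1)]\le\mathbb P(\nabla b_i>1)\le2e_i,$$
where the sums run over both $l$ and $l'$. These terms contribute at most $2\sum_i4^ie_i$. This proves (12).

For $L=1,2,4,\dots$, let $U_L=\sum_{L\le l<2L}u_l$. Lemma 6 and (12) give $\mathcal E(U_L)\le CL^\beta\Lambda$. On $\{U_L\ne0\}$ we have $b_1\ge\max(1,L-1)\ge L/2$. Hence $\mu(U_L\ne0)\le C\min(1,\Lambda/L)$. By (8),
$$\Big|\Big\langle f,\sum_j2^jh_j\Big\rangle\Big|\le C\Lambda^{1/2}\sum_{L=1,2,4,\dots}L^{\beta/2}\min(1,\Lambda/L)^{1/2}\le C\Lambda^{(1+\beta)/2}.\qquad∎$$

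*Proof of Proposition 5.* Let $E_j=\{v_j>\varepsilon\}$ and $\Lambda_0=\sum_{j\le J}\mu(E_j)$. We may assume $\Lambda_0\ge1$. The contraction argument, now in $L^\infty$, gives $0\le\psi_j\le1$ with
$$(4^{-j}W+A^*)\psi_j=4^{-j}W1_{E_j}.$$
Integrating gives $\int\psi_j\,d\mu=\mu(E_j)$, and hence $\|A^*\psi_j\|_{L^1}\le2\cdot4^{-j}\mu(E_j)$. Pairing with $v_j$ and using (9) gives
$$\langle f,2^j\psi_j\rangle=\int_{E_j}v_j\,d\mu\ge\varepsilon\mu(E_j).$$

By convexity, $A^*(\psi_j-t)_+\le1_{\{\psi_j>t\}}A^*\psi_j$. A function in the range of $A^*$ has mean zero, so its $L^1$ norm is twice the integral of its positive part. Therefore $\|A^*(\psi_j-t)_+\|_{L^1}\le\|A^*\psi_j\|_{L^1}$, and
$$\|A^*\phi_k(\psi_j)\|_{L^1}\le4\cdot4^{-j}\mu(E_j).$$
For each $k$, Lemma 7 thus applies to $h_j=2^k\phi_k(\psi_j)$ and $\tilde h_j=2^{k+1}\phi_{k+1}(\psi_j)$, with $\Lambda=14\cdot2^k\Lambda_0$. Since $\psi_j=\sum_k\phi_k(\psi_j)$,
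$$\varepsilon\Lambda_0\le C\sum_k2^{-k}(2^k\Lambda_0)^{(1+\beta)/2}\le C\Lambda_0^{(1+\beta)/2}.$$
So $\Lambda_0\le C\varepsilon^{-2/(1-\beta)}$. Let $J\to\infty$, and repeat the argument for $-f$. ∎

We now pass from one time to a whole trajectory.

**Lemma 8.** *Let $v_j^\varepsilon=\operatorname{sgn}(v_j)(|v_j|-\varepsilon)_+$. For $0<\varepsilon\le1$,*
$$\sum_j4^j\mathcal E(v_j^\varepsilon)\le C\varepsilon^{-q},\qquad \sum_j\mathbb P\Big(\max_{i\le4^j}|v_j(X_i)|>\varepsilon\Big)\le C\varepsilon^{-q-2}.$$

*Proof.* Write $h=v_j^\varepsilon$. The function $v_j-h$ takes values in $[-\varepsilon,\varepsilon]$ and equals $\varepsilon\operatorname{sgn}h$ where $h\ne0$. Thus $h\,A(v_j-h)\ge0$. Also $v_jh\ge0$, so (9) gives
$$\mathcal E(h)\le\langle Av_j,h\rangle\le2^{-j}\langle f,h\rangle.$$
By (8), $4^j\mathcal E(h)\le2\mu(|v_j|>\varepsilon)$. This proves the first bound.

The process $h(X_k)-h(X_0)+\sum_{i<k}Ah(X_i)$ is a martingale whose increments have variance at most $2\mathcal E(h)$. Moreover, $\|Ah\|_{-1}\le K\mathcal E(h)^{1/2}$. Doob's inequality and (7), applied to $Ah$, give
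$$\mathbb E\max_{i\le4^j}|h(X_i)-h(X_0)|^2\le C4^j\mathcal E(h).$$
Hence
$$\mathbb P\Big(\max_{i\le4^j}|v_j(X_i)|>2\varepsilon\Big)\le\pi(|v_j|>\varepsilon)+C\varepsilon^{-2}4^j\mathcal E(h).$$
Sum over $j$. ∎

## 4. An almost sure decomposition

Throughout this section we work under $\mathbb P$.

**Lemma 9.** *For each $j$, let $Y^j$ be an adapted process and $N^j$ a martingale on $\{0,\dots,4^j\}$, for a filtration that may depend on $j$. Assume $|Y^j_i|\le1$, $|\Delta N^j_i|\le4$ and $\sup_j[N^j]<\infty$ a.s. Assume also that, for some $q'\ge1$,*
$$\sum_j\mathbb P(|Y^j|_\infty>\varepsilon)\le C\varepsilon^{-q'},\qquad0<\varepsilon\le1.\tag{13}$$
*Let $\sigma_{jk}=\min\{i:|Y^j_i|>2^{-k}\}\wedge4^j$, and let $p>2$ and $\delta\in(0,1)$. Then:*

*(a) $\max_l|\sum_{i<l}Y^j_i\Delta N^j_i|\to0$ a.s.*

*(b) $\sup_{j,k}2^{-\delta k}V_p(N^j;[\sigma_{jk},4^j])<\infty$ a.s.*

*(c) If, for some $\alpha\in(0,1)$,*
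$$\sup_{j,k}2^{\alpha k}V_p(\phi_k(Y^j))<\infty\quad\text{a.s.},\tag{14}$$
*then $V_{p/2}(I(Y^j,N^j))\to0$ a.s.*

*Proof.* Stop each $N^j$ when its bracket first exceeds $a$. This changes nothing on $\{\sup_j[N^j]\le a\}$, and $a$ is arbitrary. So we may assume that all brackets are bounded by one constant.

(a) By BDG, the $s$-th moment of the maximum is at most $C\,\mathbb E|Y^j|_\infty^s$. By (13), this is summable in $j$ when $s>q'$.

(b) The martingale $N^{jk}=N^j-N^j_{\cdot\wedge\sigma_{jk}}$ vanishes unless $|Y^j|_\infty>2^{-k}$. Thus, for every $s\geq1$,
$$\sum_j\mathbb E\big([N^{jk}]^{s/2}\big)\le C2^{kq'}.\tag{15}$$
By (3), the sum $\sum_{j,k}2^{-\delta ks}V_p(N^{jk})^s$ has finite mean when $s>q'/\delta$.

(c) Let $Y^{jk}$ be $\phi_k(Y^j)$ frozen at level $a2^{-\alpha k}$. It vanishes before $\sigma_{jk}$, so $I(Y^{jk},N^j)=I(Y^{jk},N^{jk})$. By (4) and (15),
$$\Big(\sum_j\mathbb E\,V_{p/2}(I(Y^{jk},N^j))^s\Big)^{1/s}\le C2^{-k(\alpha-q'/s)}.$$
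Take $s>q'/\alpha$ and sum over $k$ using Minkowski's inequality. It follows that $\sum_kV_{p/2}(I(Y^{jk},N^j))\to0$ a.s. On the event that the supremum in (14) is at most $a$, we have $\sum_kY^{jk}=Y^j$ for all $j$. Since $V_{p/2}$ is a seminorm and $a$ is arbitrary, (c) follows. ∎

Fix an admissible $\xi$ with $\|\xi\|_*=1$, and apply §3 to $f=\bar\xi$. Put $n=4^j$ and $S=2^{-j}S^\xi$ on $\{0,\dots,n\}$. We omit $j$ from the notation for processes. Limits are taken as $j\to\infty$.

**Truncation.** For $\zeta\in L^2(\mathcal F_1)$, consider the martingale with increments $2^{-j}(\zeta_i-\bar\zeta(X_i))$. Replacing $\zeta$ by $\zeta1_{\{|\zeta|\le2^j\}}$ gives a martingale $N^\zeta$ with increments bounded by $2$. The expected $1$-variation of the difference is at most $2^{j+1}\mathbb E[|\zeta|1_{\{|\zeta|>2^j\}}]$, which is summable in $j$. So this $1$-variation tends to zero a.s. The ergodic theorem then gives $\limsup[N^\zeta]\le\mathbb E\zeta^2$ a.s. The same argument applies to the backward differences in (6).

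With $N=N^{\xi+g}$ and $Q_i=-2^{-j}\hat g(X_i)$, identity (6) now gives
$$S=N+\hat N+(Q-Q_0)+R,\tag{16}$$
where, almost surely,
$$\limsup\Big([S]+[N]+[\hat N]+\sum_{i\le n}Q_i^2\Big)\le c,\qquad V_1(R)\to0.\tag{17}$$
Here $\hat N^\dagger_i=\hat N_{n-i}-\hat N_n$ is a martingale for the filtration $\sigma(X_{n-i},\dots,X_n)$, with increments bounded by $2$.

Next, let $U=(-1)\vee(v_j\wedge1)$ and define
$$Y_i=U(X_i),\qquad M_k=N^\xi_k+\sum_{i<k}\big(U(X_{i+1})-PU(X_i)\big).$$
The martingale $M$ has increments bounded by $4$. Define $D$ by
$$S=M-(Y-Y_0)+D.\tag{18}$$
By Lemma 8, $Y$ satisfies (13), and $\max_{i\le n}|v_j(X_i)|\to0$ a.s. The reversed process $Y_i^\dagger=Y_{n-i}$ is adapted to the backward filtration. So Lemma 9 applies to both $(Y,N)$ and $(Y^\dagger,\hat N^\dagger)$.

**Proposition 10.** *Almost surely, $V_1(D)\to0$ and $\limsup([M]+[Y])\le c$. For every $p>2$, the processes $Y$ satisfy (14) for some $\alpha\in(0,1)$, and $V_p(Y)\to0$ a.s.*

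*Proof. Step 1: the drift.* By (9), up to the truncation error in $N^\xi$, the increment $\Delta D_i$ equals
$$(2^{-j}f-AU)(X_i)=4^{-j}(Wv_j)(X_i)+A(v_j-U)(X_i).$$
The absolute values of the first term sum to at most $\max_{i\le n}|v_j(X_i)|\cdot n^{-1}\sum_{i<n}W(X_i)$, which tends to zero a.s.

For large $j$, the trajectory up to time $n$ lies in $\{|v_j|\le\frac12\}$. On this set $|A(v_j-U)|\le P|v_j-U|$. Since $(t-\frac12)_+\le t^2$,
$$\int_{\{|v_j|\le1/2\}}P|v_j-U|\,d\pi=\mathbb E\big[1_{\{|v_j(X_0)|\le1/2\}}(|v_j(X_1)|-1)_+\big]\le2\mathcal E(v_j^\varepsilon)\quad\text{with }\varepsilon=\tfrac12.$$
By Lemma 8, this bound is summable in $j$ even after multiplication by $n=4^j$. Hence $V_1(D)\to0$ a.s.

*Step 2: the brackets.* By (16) and summation by parts,
$$\begin{aligned}\sum_{i<l}Y_i\Delta S_i={}&\sum_{i<l}\big(Y_i\Delta N_i+Y_{i+1}\Delta\hat N_i+Y_i\Delta R_i\big)+Y_lQ_l-Y_0Q_0\\&-\sum_{i<l}\Delta Y_i\,(\Delta\hat N_i+Q_{i+1}).\end{aligned}$$
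The first line of the right side tends to zero a.s., uniformly in $l\le n$. This follows from (17), from $|Y|_\infty\to0$, and from Lemma 9(a) in both time directions. For large $j$, the second line is at most $c[Y]_l^{1/2}$ in absolute value.

On the other hand, (18) gives
$$[Y]_l=Y_l^2-Y_0^2-2\sum_{i<l}Y_i(\Delta M_i-\Delta S_i+\Delta D_i).$$
Thus, for large $j$ and all $l\le n$,
$$[Y]_l\le1+c[Y]_l^{1/2}+2\Big|\sum_{i<l}Y_i\Delta M_i\Big|.$$
Also $[M]_l\le3([Y]_l+[S]+[D])$. So there is a universal constant $c_0$ such that a.s., for large $j$ and all $l\le n$,
$$[M]_l+[Y]_l\le c_0\Big(1+\Big|\sum_{i<l}Y_i\Delta M_i\Big|\Big).\tag{19}$$
Let $\tau$ be the first $l$ with $[M]_l>2c_0$, or $n$ if there is none. The stopped martingale has bracket at most $2c_0+16$. Lemma 9(a) therefore gives $\sum_{i<\tau}Y_i\Delta M_i\to0$ a.s. By (19), $[M]_\tau+[Y]_\tau\le c_0+o(1)$. Hence $\tau=n$ for large $j$, and the bracket bound follows.

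*Step 3: the variation.* Fix $2<p'<p$ and $0<\delta<1-p'/p$. If $|Y|_\infty\le2^{-k}$, then $\phi_k(Y)=0$. Otherwise, let $\sigma\le\sigma'$ be the first and last times at which $|Y_i|>2^{-k}$. By (16) and (18),
$$\begin{aligned}V_{p'}(Y;[\sigma,\sigma'])\le{}&V_{p'}(M;[\sigma,n])+V_{p'}(N;[\sigma,n])+V_{p'}(\hat N;[0,\sigma'])\\&+2\Big(\sum_iQ_i^2\Big)^{1/2}+V_1(R)+V_1(D).\end{aligned}$$
Apply Lemma 9(b) to $(Y,M)$, $(Y,N)$ and $(Y^\dagger,\hat N^\dagger)$. The right side is then at most $\Theta2^{\delta k}$, with an a.s. finite $\Theta$ that does not depend on $j$ or $k$.

Since $\phi_k(Y)$ vanishes outside $[\sigma,\sigma']$, we get $V_{p'}(\phi_k(Y))\le1+\Theta2^{\delta k}$. Since $|\phi_k|\le2^{-k}$,
$$V_p(\phi_k(Y))\le(2^{1-k})^{1-p'/p}\,(1+\Theta2^{\delta k})^{p'/p}.$$
This proves (14) with $\alpha=1-p'/p-\delta$. For each fixed $k$, we have $\phi_k(Y)=0$ for large $j$. Dominated convergence in $k$ gives $V_p(Y)\to0$ a.s. ∎

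## 5. Quenched bounds for both levels

For nonnegative random variables $H_n$ and $a\ge0$, write $H_n\preceq a$ if
$$\limsup_n\mathbb P_x(H_n>t)\le ca/t\qquad\text{for all }t>0,\text{ for }\pi\text{-a.e. }x.$$
Such bounds can be added. If $H_n^2\preceq1$ and $(H'_n)^2\preceq1$, then $H_nH_n'\preceq1$.

A $\mathbb P$-a.s. statement holds $\mathbb P_x$-a.s. for $\pi$-a.e. $x$. In particular, $\limsup H_n\le c$ a.s. implies $H_n\preceq1$. Also, a countable family of $(\mathcal F_i)$-martingales under $\mathbb P$ consists of $\mathbb P_x$-martingales for $\pi$-a.e. $x$, because the $\mathcal F_i$ are countably generated and $X_0$ is $\mathcal F_0$-measurable.

**Proposition 11.** *For admissible $\xi,\xi'$ and $p>2$,*
$$n^{-1}V_p(S^\xi;[0,n])^2\preceq\|\xi\|_*^2,\qquad n^{-1}V_{p/2}(I(S^\xi,S^{\xi'});[0,n])\preceq\|\xi\|_*\|\xi'\|_*.$$

*Proof.* By homogeneity, assume $\|\xi\|_*=\|\xi'\|_*=1$. Since variation is monotone in the interval, it suffices to take $n=4^j$. We use the notation of §4, with primes for objects associated with $\xi'$.

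By Step 2 above, $M$ a.s. coincides, for large $j$, with a stopped martingale whose bracket is bounded by a universal constant. Applying (3) under $\mathbb P_x$ gives $V_p(M)^2\preceq1$. The same argument gives $V_p(N)^2\preceq1$. Using first (18) and Proposition 10, and then (16) and (17), we obtain
$$V_p(S)^2\preceq1,\qquad V_p(\hat N)^2\preceq1.\tag{20}$$
This proves the first assertion.

For the second, we use three elementary bounds, valid for arbitrary sequences $y,z$:
$$V_{p/2}(I(y,z))\le V_{p/2}(I(z,y))+V_p(y)V_p(z)+[y]^{1/2}[z]^{1/2},\tag{21}$$
$$V_{p/2}(I(y,z))+V_{p/2}(I(z,y))\le2V_p(y)V_1(z),\tag{22}$$
$$V_{p/2}(I(y,z))\le\big(V_p(y)+[y]^{1/2}\big)\Big(\sum_iz_i^2\Big)^{1/2}.\tag{23}$$
They follow from the definition of $I$, Cauchy–Schwarz, and the identities
$$I(y,z)_{s,t}=\sum_{s\le i<t}\Delta y_i\,(z_t-z_{i+1})=y_{s,t}z_{s,t}-I(z,y)_{s,t}-\sum_{s\le i<t}\Delta y_i\Delta z_i.$$

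By (18) for $S$ and (16) for $S'$,
$$I(S,S')=I(M,S')+I(D,S')-I(Y,N')-I(Y,\hat N')-I(Y,Q')-I(Y,R').$$
We show that the $p/2$-variation of each term is $\preceq1$.

* For $I(M,S')$, it suffices by (21) to treat $I(S',M)$. Freeze $S'$ at level $\sqrt t$, stop $M$ as above, and apply (4) under $\mathbb P_x$ with $s=2$. This gives
$$\mathbb P_x\big(V_{p/2}(I(S',M))>t\big)\le\mathbb P_x\big(V_p(S')^2>t\big)+c/t+o(1).$$
Now use (20).
* For $I(D,S')$ and $I(Y,R')$, use (22). For $I(Y,Q')$, use (23). In each case the required bounds are in (17), (20) and Proposition 10.
* Lemma 9(c) gives $V_{p/2}(I(Y,N'))\to0$ a.s.
* Finally, $I(\hat N',Y)_{s,t}=I(Y^\dagger,(\hat N')^\dagger)_{n-t,n-s}$. Conditions (13) and (14) are invariant under time reversal. So Lemma 9(c) gives $V_{p/2}(I(\hat N',Y))\to0$ a.s. The bound for $I(Y,\hat N')$ follows from (21), together with (17), (20) and Proposition 10. ∎

## 6. Proofs of the limit theorems

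### Proof of Theorem 2

**Approximation.** By (2), the form $\langle Au,w\rangle$ is bounded and coercive on the Hilbert space obtained by completing $L^2(\pi)/\{\mathcal E=0\}$ for the norm $\mathcal E^{1/2}$. By Lax–Milgram, each component of $\bar\xi$ is represented through this form by an element of the completion. Approximating that element by functions in $L^2(\pi)$ gives $u_r$ with $\|Au_r-\bar\xi\|_{-1}\to0$.

Any such sequence is $\mathcal E$-Cauchy, because $\mathcal E(u)^{1/2}\le\|Au\|_{-1}$. So $m$ exists. Since $\|\cdot\|_{L^2}\le\sqrt2\|\cdot\|_{-1}$, we have $\bar m=\lim(\bar\xi-Au_r)=0$. Put $\xi^r=m-\nabla u_r$. Then $\varepsilon_r:=\|\xi-\xi^r\|_*\to0$.

For scalar admissible $\zeta$,
$$|\mathbb E[\zeta u(X_1)]|=|\mathbb E[\zeta\nabla u]+\langle\bar\zeta,u\rangle|\le\sqrt2\,\|\zeta\|_*\,\mathcal E(u)^{1/2}.$$
It follows that $\gamma$ exists and that $\gamma_r:=\mathbb E[\xi^r\otimes u_r(X_1)]\to\gamma$.

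**Part (a).** By Proposition 11 and bilinearity, with variations over $[0,n]$,
$$n^{-1}V_p(S^\xi-S^{\xi^r})^2\preceq\varepsilon_r^2,$$
$$n^{-1}V_{p/2}\big(I(S^\xi,S^\xi)-I(S^{\xi^r},S^{\xi^r})\big)\preceq\varepsilon_r(\|\xi\|_*+\varepsilon_r).$$
The constants do not depend on $r$. It therefore suffices to prove (a) with $(\xi^r,\gamma_r)$ in place of $(\xi,\gamma)$, for each fixed $r$.

Let $w_i=u_r(X_i)$, so that $S^{\xi^r}=S^m-(w-w_0)$. Almost surely, $\sum_{i\le n}|w_i|^2=O(n)$ and $\max_{i\le n}|w_i|=o(\sqrt n)$. Hence
$$\Big(\sum_{i\le n}|w_i|^p\Big)^{1/p}=o(\sqrt n)\quad\text{a.s.}\tag{24}$$
This settles the first level. At the second level, summation by parts gives
$$\big(I(S^{\xi^r},S^{\xi^r})-I(S^m,S^m)\big)_{s,t}=\sum_{s\le i<t}(m_i\otimes w_{i+1}-w_i\otimes\xi^r_i)+w_s\otimes S^{\xi^r}_{s,t}-S^m_{s,t}\otimes w_t.$$
By (24), Cauchy–Schwarz and Proposition 11, the last two terms have $p/2$-variation $o(n)$ in $\mathbb P_x$-probability.

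The summands in the first term are stationary and integrable. Since $\bar m=0$, their mean is $\mathbb E[(m+w_0-w_1)\otimes w_1]=\gamma_r$. By the ergodic theorem, their centred partial sums a.s. have supremum $o(n)$ and $1$-variation $O(n)$. Since $p/2>1$, their $p/2$-variation is $o(n)$.

This proves (a). Taking a sequence $p\downarrow2$ makes the null set independent of $p$.

**Part (b).** For a.e. $x$, the process $S^m$ is a $\mathbb P_x$-martingale. The ergodic theorem gives convergence of its averaged conditional covariances to $\Sigma$. Applied at countably many truncation levels, it also gives the conditional Lindeberg condition. So the martingale invariance principle holds under $\mathbb P_x$.

Hopf's ergodic theorem for $P$ gives $\sup_nn^{-1}\sum_{i<n}\mathbb E_x|m_i|^2<\infty$ for a.e. $x$. Martingales that converge in law and have bounded expected brackets converge jointly with their Itô iterated integrals [KP, Theorem 2.2]. Together with (a), this gives, in law under $\mathbb P_x$,
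$$\big(n^{-1/2}S^\xi_{\lfloor n\cdot\rfloor},\ n^{-1}I(S^\xi,S^\xi)_{0,\lfloor n\cdot\rfloor}\big)\to\mathbf B^{\Sigma,\gamma}_{0,\cdot}.$$

Let $\ell_i=V_1(Z;[i,i+1])$. For integers $s\le t$,
$$\mathbb Z_{s,t}=I(S^\xi,S^\xi)_{s,t}+\sum_{s\le i<t}\mathbb Z_{i,i+1},\qquad|\mathbb Z_{i,i+1}|\le\ell_i^2.$$
The ergodic theorem and $\max_{i\le n}\ell_i=o(\sqrt n)$ give the claimed convergence of $\mathbf Z^n_{0,\cdot}$.

For tightness, cut each interval of a partition of $[0,n]$ at its first and last integer points, if it has any. Chen's relation gives
$$V_p(Z)^2+V_{p/2}(\mathbb Z)\le c\Big(V_p(S^\xi)^2+V_{p/2}(I(S^\xi,S^\xi))+\sum_{i<n}\ell_i^2\Big).$$
After division by $n$, the right side is tight under $\mathbb P_x$, by Proposition 11 and the ergodic theorem. ∎

### Proof of Theorem 1

Work on path space with its natural filtration. Let $\theta$ be the time-one shift, so that $P=T_1$, and take $\xi=Z_1$.

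For $u\in\mathcal C$,
$$\int_0^1\|T_su\|_{\mathcal H^1}^2\,ds=\tfrac12\big(\|u\|_{L^2}^2-\|T_1u\|_{L^2}^2\big)\le\mathcal E(u),\tag{25}$$
and the same holds for $T_s^*$. By the core property, (S) extends to $u\in\operatorname{Dom}\mathcal L$ and $w\in\operatorname{Dom}\mathcal L^*$. For $t\le1$ and $u,w\in\mathcal C$, we get
$$|\langle u-T_tu,w\rangle|=\Big|\int_0^t\langle\mathcal LT_{s/2}u,T^*_{s/2}w\rangle\,ds\Big|\le2K\,\mathcal E(u)^{1/2}\mathcal E(w)^{1/2}.$$
By density, the bound holds on $L^2(\pi)$. Taking $t=1$ gives (2). The bound also shows that $Pu=u$ forces $T_tu=u$ for all $t$, so that $u$ is constant. By the Markov property, $\theta$ is ergodic.

Let $\mathcal J=\int_0^1T_s\,ds$. The adjoint version of (25) gives $\|\mathcal Jh\|_{-1}\le\|h\|_{\mathcal H^{-1}}$ for $h\in L^2(\pi)$. Since $\bar\xi=\mathcal JF$, the variable $\xi$ is admissible.

Put $F_\lambda=-\mathcal L\Phi_\lambda=F-\lambda\Phi_\lambda$. By (R), $F_\lambda\to F$ in $L^2$. By (R) and (S), $F_\lambda$ is Cauchy for the $\mathcal H^{-1}$ norm, so it converges to $F$ in that norm too. Since $A\Phi_\lambda=\mathcal JF_\lambda$, Theorem 2 applies with $u_r=\Phi_{1/r}$.

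It remains to identify the constants. The variable $m$ is the $L^2$ limit of the Dynkin martingales of $\Phi_\lambda$ at time one. Hence
$$\Sigma=\lim_\lambda\pi(F_\lambda\otimes\Phi_\lambda+\Phi_\lambda\otimes F_\lambda)=G+G^{\mathsf T}.$$
By the Markov property and the identity $\int_0^sT_rF_\lambda\,dr=\Phi_\lambda-T_s\Phi_\lambda$,
$$\gamma=\lim_\lambda\int_0^1\pi(F\otimes T_s\Phi_\lambda)\,ds,\qquad \mathbb E\mathbb Z_{0,1}=\lim_\lambda\int_0^1\pi\big(F\otimes(\Phi_\lambda-T_s\Phi_\lambda)\big)\,ds.$$
Their sum is $G$. ∎

### Proof of Corollary 3

Let $\mathbf P_0$ be the law of $\omega$ conditioned on $0$ being in the infinite cluster. Put $\nu(\omega)=\sum_z\omega(0,z)$, $b=\mathbf E_0\nu$ and $d\pi=b^{-1}\nu\,d\mathbf P_0$. Consider the discrete-time jump chain of the walk. Let $\xi$ be its first step, and let $X_k$ be the environment seen from its position at time $k$. The field $\mathcal F_k$ is generated by $\omega$ and the first $k$ steps.

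By symmetry and stationarity of the conductances, $(X_0,X_1,\xi)$ has the same law as $(X_1,X_0,-\xi)$. So the chain is reversible and
$$\pi(\bar\xi u)=-\tfrac12\mathbb E[\xi\nabla u].$$
The moment assumption gives $\xi\in L^2$, so $\xi$ is admissible.

Let $\tau_z$ denote translation by $z$. If $Pu=u$, then $\mathcal E(u)=0$, so $u(\tau_z\omega)$ is constant as $z$ ranges over the infinite cluster. This value is a translation-invariant function of $\omega$, and hence deterministic. So the chain is ergodic, and Theorem 2(b) applies to $S^\xi_{\lfloor t\rfloor}$, with limit $\mathbf B^{\Sigma,\gamma}$.

The continuous-time walk is $S^\xi_{J(t)}$, where $J(t)$ counts its jumps. The holding times are i.i.d. standard exponentials divided by $\nu(X_i)$. They form an ergodic sequence with mean $1/b$, so $J(t)/t\to b$ a.s. Iterated sums and variation norms are invariant under this time change. The claim follows with $\Sigma'=b\Sigma$ and $G'=b\gamma$.

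Under the last assumption of the corollary, $\mathbf P_0$ is the unconditioned law. For $y\in\mathbb R^d$, bounded $u$ and $|e|=1$, Cauchy–Schwarz gives
$$b\,\mathbb E(y\cdot\xi+\nabla u)^2\ge\mathbf E\big[\omega(0,e)(y\cdot e+u\circ\tau_e-u)^2\big]\ge\frac{(y\cdot e)^2}{\mathbf E[1/\omega(0,e)]}.$$
The variable $y\cdot m$ is an $L^2$ limit of variables $y\cdot\xi+\nabla u$ with $u$ bounded. So $\Sigma'$ is positive definite. ∎

## 7. Proof of Theorem 4

**The process.** Split the positive integers into consecutive blocks $\mathcal I_k$, $k\ge1$, of sizes $\lceil\exp(16^k)\rceil$. Put $a_i=2^{-i}$ and $s_i=\sqrt{2a_i}$. With independent Brownian motions $B^k$, let
$$dX^i=-\Big(a_iX^i+s_i\sum_{l\in\mathcal I_k,\ l<i}s_lX^l\Big)dt+s_i\,dB^k,\qquad i\in\mathcal I_k.$$
On each block, the drift is $-HX$, where $H$ is triangular with positive diagonal and $H+H^{\mathsf T}=ss^{\mathsf T}$. Hence the standard Gaussian product measure $\pi$ on $\mathbb R^{\mathbb N}$ is invariant, and the stationary process is mixing. The time reversal has drift $-H^{\mathsf T}X$. Polynomials in finitely many coordinates are dense and invariant under both semigroups, so they form a common core.

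**The observable.** Put $F_k=\sum_{i\in\mathcal I_k}s_ix_i$ and $\mathcal D_k=\sum_{i\in\mathcal I_k}s_i\partial_i$. Then
$$\|u\|_{\mathcal H^1}^2=\tfrac12\sum_k\|\mathcal D_ku\|_{L^2}^2,\qquad\langle F_k,u\rangle=\pi(\mathcal D_ku).$$
So $\|F_k\|_{\mathcal H^{-1}}\le\sqrt2$, and also $\|F_k\|_{L^2}\le\sqrt2$. Define $F=\sum_k2^{-k}F_k\in L^2\cap\mathcal H^{-1}$.

Solving the triangular system $(\lambda+H^{\mathsf T})y=s$ gives
$$(\lambda-\mathcal L)^{-1}F_k=\sum_{i\in\mathcal I_k}\frac{s_ix_i}{\lambda+a_i}\prod_{l\in\mathcal I_k,\ l>i}\frac{\lambda-a_l}{\lambda+a_l}.\tag{26}$$
The coefficients converge as $\lambda\downarrow0$, so each $F_k$ satisfies (R). The standard bound $\lambda\|\Phi_\lambda\|_{L^2}^2+\|\Phi_\lambda\|_{\mathcal H^1}^2\le\|F\|_{\mathcal H^{-1}}^2$, applied to the tails of the series, shows that $F$ satisfies (R).

**Failure of tightness.** Under $\pi$, the variables $\eta_i=\sqrt{a_i}\,\Phi_{a_i}$ form a centred Gaussian family. Let $i<l$ belong to $\mathcal I_k$. By (26), the coefficient of $x_i$ in $\eta_l$ is zero, while its coefficient in $\eta_i$ is at least
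$$2^{-k-1/2}\prod_{r\ge1}\frac{1-2^{-r}}{1+2^{-r}}.$$
Thus $\|\eta_i-\eta_l\|_{L^2}\ge c2^{-k}$ with $c>0$. Sudakov's minoration gives
$$\pi\Big(\max_{i\in\mathcal I_k}\eta_i\Big)\ge c2^{-k}\sqrt{\log|\mathcal I_k|}\to\infty.$$
A Gaussian supremum that is finite with positive probability is integrable; see [LT, Chapter 3] for this and for Sudakov's bound. Therefore
$$\sup_i|\eta_i(x)|=\infty\qquad\text{for }\pi\text{-a.e. }x.\tag{27}$$

For a.e. $x$, the variables $Z_n$ are Gaussian under $\mathbb P_x$. Tightness of $Z_n/\sqrt n$ would then force $\mathbb E_xZ_n=O(\sqrt n)$. Put $h=\int_0^1T_s|F|\,ds\in L^2(\pi)$. Hopf's ergodic theorem gives, for a.e. $x$,
$$\sup_{n\le t\le n+1}|\mathbb E_xZ_{n,t}|\le\big(T_n(h^2)(x)\big)^{1/2}=O(\sqrt n).$$
So tightness would give $|\mathbb E_xZ_t|\le C_x(1+\sqrt t)$ for all $t$. Then
$$\Phi_{a_i}(x)=a_i\int_0^\infty e^{-a_it}\,\mathbb E_xZ_t\,dt=O(a_i^{-1/2}),$$
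contradicting (27). ∎
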